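\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\jl}{\langle\lambda\rangle}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}

\begin{document}

\title{On the long time behavior of the massive Thirring model on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

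\begin{abstract}
\noindent We prove that every solution of the massive Thirring model on the circle with initial data in $H^1$
converges in $L^2$ to an almost periodic solution in each time direction. Up to a time dependent phase,
asymptotic almost periodicity holds for all data of finite charge.
\end{abstract}

\section{Introduction}
This paper is concerned with the massive Thirring model
\begin{equation}\label{e:MTM}
i(u_t+u_x)+v+|v|^2u=0,\qquad i(v_t-v_x)+u+|u|^2v=0
\end{equation}
on a circle $\R/L\Z$ of arbitrary length. We write $q=(u,v)$, and $L^2$, $H^1$ denote spaces of $\C^2$-valued
functions on the circle. The flow of \eqref{e:MTM} on smooth data is global and extends to a continuous flow
on $L^2$. This flow preserves $H^1$ and the charge $Q=\|u\|_2^2+\|v\|_2^2$. These facts are due to Candy \cite{Ca} on the line, and they
pass to the circle by finite speed of propagation. Our aim is to describe all solutions as $t\to\pm\infty$.

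Equation \eqref{e:MTM} is the compatibility condition of $\psi_x=U\psi$, $\psi_t=V\psi$ (cf. \cite{KM}), where
\begin{align*}
U&=\Big(-i\zeta+\tfrac i4(|v|^2-|u|^2)\Big)\si+\tfrac12\big(\la J_v-\la^{-1}J_u\big),&
\zeta&=\tfrac14(\la^2-\la^{-2}),\\
V&=\Big(-i\eta+\tfrac i4(|v|^2+|u|^2)\Big)\si+\tfrac12\big(\la J_v+\la^{-1}J_u\big),&
\eta&=\tfrac14(\la^2+\la^{-2}),
\end{align*}
$\la\in\C^*=\C\setminus\{0\}$, and
\[
\si=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J_w=\begin{pmatrix}0&w\\-\bar w&0\end{pmatrix}.
\]
Let $X(x,\la)$ solve $X_x=UX$, $X(0)=I$. Put $M=X(L)$, $\Delta=\mathop{\rm tr}M$ and $R=\Delta^2/4-1$.
The spectral curve $y^2=R(\la)$ is conserved by the flow. Its branch points can accumulate at both $0$ and $\infty$.
The spectral problem is not self-adjoint, and we make no assumption on the position or the multiplicity of the zeros of $R$.
Let $\B$ be the closure in $\C^*$ of $\{\la\in\R\cup i\R\,|\,R(\la)<0\}$.

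A continuous function $\R\to L^2$ is {\em almost periodic} if its translates form a precompact set for the uniform norm.

\begin{Th}\label{Th:main}
Let $q(t)$ be the solution of \eqref{e:MTM} with initial data $q_0\in L^2$.
\begin{itemize}
\item[$(i)$] The orbit $\{q(t)\,|\,t\in\R\}$ is precompact in $L^2$.
\item[$(ii)$] There are a continuous function $\alpha:\R\to\R$ and almost periodic functions $w^\pm:\R\to L^2$ such that
\[
\lim_{t\to\pm\infty}\|e^{-i\alpha(t)}q(t)-w^\pm(t)\|_{2}=0 .
\]
\item[$(iii)$] If each multiple zero of $R$ is real or is a double zero lying in $\B$, then $e^{-i\alpha(t)}q(t)$ is itself almost periodic.
\end{itemize}
\end{Th}

\begin{Th}\label{Th:H1}
If $q_0\in H^1$, then $(ii)$ and $(iii)$ hold with $\alpha=0$, and $w^\pm$ are solutions of \eqref{e:MTM}.
Moreover, $q(t)$ is almost periodic for all $q_0$ in an open dense subset of $H^1$ which contains $0$.
\end{Th}

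In both theorems the topology for $q(t)$ is that of $L^2$. We do not know whether $\alpha$ can be dropped for data in $L^2\setminus H^1$.

\vspace{0.2cm}

\noindent\textit{Applications:} By $(i)$, no solution concentrates charge or transfers it to arbitrarily high frequencies, even in infinite time.
The phase cancels in the charge density, the current and the bilinear form $u\bar v$. By $(ii)$, these
observables are asymptotically almost periodic in $L^1$ for every solution of finite charge. In particular they have time averages.

\vspace{0.2cm}

Section \ref{sec:lax} contains the facts about the Lax operator that we need, and Section \ref{sec:compact} proves $(i)$.
In Section \ref{sec:diff} we construct a differential with purely imaginary periods on the spectral curve.
The real part of its primitive is obtained as a Lyapunov exponent in time.
Section \ref{sec:uniformity} bounds the associated Baker--Akhiezer function uniformly in $t$.
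Theorems \ref{Th:main} and \ref{Th:H1} are deduced in Sections \ref{sec:linear} and \ref{sec:H1}.

\vspace{0.2cm}

\noindent\textit{Related results:} Finite gap solutions of \eqref{e:MTM} are constructed in \cite{Da,EGH}, and small localized
solutions on the line are described in \cite{CL}. We are not aware of an earlier description of the long time behavior
of general solutions on the circle, even small ones.
Almost periodicity of all spatially periodic solutions is known for several equations with a self-adjoint Lax operator, among them KdV \cite{MT},
defocusing NLS \cite{GK} and half-wave maps \cite{GL}. For focusing NLS, normalized differentials \cite{KLT} and
Birkhoff coordinates \cite{KT} have been constructed locally, under restrictions on the multiple eigenvalues.

At each of its two ends, the operator $\partial_x-U$ resembles the Lax operator of the derivative NLS equation. For the
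compactness problem for that equation see \cite{KNV,BP}. Our proof of $(i)$ uses the rotation number of
Johnson and Moser \cite{JM}. Normalizing differentials by the reality of their periods goes back at least to \cite{Kr}, and
describing singular spectral data by points of a Grassmannian to \cite{SW}.

\section{Lax operator}\label{sec:lax}
Matrices carry the Euclidean operator norm. Put
\[
\jl=|\la|+|\la|^{-1},\qquad \Lambda(\la)=L\,|\im\zeta|,\qquad S=\{\pi/8\le\arg\la\le3\pi/8\}.
\]
Let $\RR$ be the union of the twelve rays $\arg\la\in\frac\pi8\Z$ which are not on the coordinate axes.
Let $\gamma(\la)\ge0$ be the logarithm of the spectral radius of $M(\la)$. It is continuous and subharmonic, and it is
harmonic outside $\{\gamma=0\}=\{\Delta\in[-2,2]\}$. By Gronwall's inequality, $\log\|X(x,\la)\|\le C\jl^2$ for $0\le x\le L$.

\vspace{0.2cm}

\noindent\textit{Symmetries:} Every transfer matrix $G$ of $U$ or $V$ satisfies
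\begin{equation}\label{e:sym}
\det G=1,\qquad G(-\la)=\si G(\la)\si,\qquad G(\bar\la)^*=G(\la)^{-1}.
\end{equation}
So $G$ is unitary for $\la\in\R$, it preserves $|\psi_1|^2-|\psi_2|^2$ for $\la\in i\R$, and $\|G\|$ is invariant under
reflection in both axes. Also $\Delta$ is real on both axes, and $\R\setminus\{0\}\subset\B$.

The {\em parity} $(u,v,x,\la)\mapsto(v,u,-x,\la^{-1})$ preserves \eqref{e:MTM} and the linear system.
It turns each statement about $\la\to\infty$ into one about $\la\to0$. We only write out the former.

\vspace{0.2cm}

\noindent\textit{Reduced potentials:} Put $d=(\|v\|_2^2-\|u\|_2^2)/4L$ and
$\theta(x)=\int_0^x\big(\frac14(|v|^2-|u|^2)-d\big)$. The periodic gauge transformation $\psi\mapsto e^{-i\theta\si}\psi$
multiplies $u,v$ by $e^{-2i\theta}$, leaves $M$ unchanged, and replaces $U$ by
\begin{equation}\label{e:reduced}
U=-i(\zeta-d)\si+\tfrac12(\la J_v-\la^{-1}J_u).
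\end{equation}
We call any $a=(u,v,d)\in L^2\times\R$ a {\em reduced potential} and attach the matrix \eqref{e:reduced} to it.
The map $q\mapsto a$ is continuous. The next three lemmas are stated for reduced potentials. By undoing the gauge transformation
they also apply to $q$.

\begin{Lemma}\label{Lem:riccati}
Let $\K$ be a compact set of reduced potentials. There are a neighborhood ${\mathcal U}$ of $\K$ and $r,C>1$ with the following properties.
For $a\in{\mathcal U}$ and $\la\in S$, $|\la|\ge r$, there are Floquet solutions
\[
\psi^+=\psi^+_1\,(1,m^+)^T,\qquad\psi^-=\psi_2^-\,(m^-,1)^T
\]
with $m^\pm$ periodic in $x$, continuous in $a$, and $\|m^\pm\|_\infty\le\frac12$, $\|m^\pm\|_2\le C/|\la|$.
The multiplier of $\psi^+$ is $e^\kappa$, where
\[
\kappa=\int_0^L\frac{\partial_x\psi_1^+}{\psi_1^+}\,dx=-iL\zeta+O(1),\qquad\re\kappa>0 .
\]
As $\la\to\infty$ in $S$, uniformly on $\K$,
\begin{equation}\label{e:limits}
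\|m^\pm\|_\infty\to0,\quad\|\la m^++i\bar v\|_2\to0,\quad\kappa+iL\zeta\to i\big(Ld-\tfrac12\|v\|_2^2\big).
\end{equation}
\end{Lemma}
{\em Proof.} The Riccati equation $m_x=2i(\zeta-d)m+U_{21}-U_{12}m^2$ for a periodic function $m=m^+$ reads
\[
m=K(U_{21}-U_{12}m^2),
\]
where $K$ is convolution on $\R$ with $e^{2i(\zeta-d)x}1_{x>0}$. For $\la\in S$ this kernel is dominated by $k(x)=e^{-|\la|^2x/4}1_{x>0}$.

Put $\delta=\|k*(|U_{12}|+|U_{21}|)\|_\infty$. For $|\la|\ge1$ the Cauchy--Schwarz inequality gives $\delta\le C\|(u,v)\|_2$,
and $\delta=O(1/|\la|)$ if $u,v$ are bounded. Hence $\delta\to0$ uniformly on $\K$, and $\delta\le\frac12$ on a bounded neighborhood of $\K$ for
$|\la|\ge r$. The contraction principle gives a solution with $\|m\|_\infty\le\delta$, and Young's inequality gives
$\|m\|_2\le C/|\la|$. The function $m^-$ is obtained in the same way.

The operators $-2i\zeta K$ are uniformly bounded on $L^2$, and they tend strongly to the identity, as one sees on Fourier modes.
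This gives $\la m^+\to-i\bar v$. The claims about $\kappa$ follow from $\kappa=-iL(\zeta-d)+\int_0^LU_{12}m^+$.
\finishproof

By the symmetries, Lemma \ref{Lem:riccati} implies
\begin{equation}\label{e:gamma}
\gamma=\Lambda+O(1)\quad\mbox{on }\RR .
\end{equation}

\begin{Lemma}\label{Lem:sign}
For each reduced potential there is $r>1$ such that, for $\pi/8\le\arg\la<\pi/2$ and $|\la|\ge r$, every Floquet solution
$\psi\ne0$ with multiplier $\mu$ satisfies
\[
(|\mu|^2-1)\big(|\psi_1(x)|^2-|\psi_2(x)|^2\big)>0\quad\mbox{for all }x .
\]
\end{Lemma}
{\em Proof.} The matrix $\si J_w$ is Hermitian of norm $|w|$, and $2\im\zeta=(1+|\la|^{-4})\re\la\,\im\la$. Thus
\[
\partial_x\big(|\psi_1|^2-|\psi_2|^2\big)\ge\re\la\,\big(\im\la-|u|-|v|\big)|\psi|^2 .
\]
Divide $[x,x+L]$ into intervals $I$ of length comparable to $|\la|^{-2}$. On each of them $\int_I\|U\|\le C$, so $|\psi|$ varies by
a bounded factor. The mean of $|u|+|v|$ over $I$ is at most $C|\la|\,\|(u,v)\|_{L^2(I)}=o(|\la|)$, uniformly in $I$.
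Since $\im\la\ge|\la|\sin\frac\pi8$, the right hand side has positive integral over each $I$ for large $|\la|$.
\finishproof

\begin{Lemma}\label{Lem:axis}
As $\la\to\infty$ along $i\R$, $\log\|M(\la)\|=o(|\la|)$, uniformly on compact sets of reduced potentials.
\end{Lemma}
{\em Proof.} Here $\zeta$ is real. The unitary substitution $\psi=e^{-i(\zeta-d)x\si}\phi$ gives $\phi_x=A\phi$, where $A$ is off-diagonal with
entries $e^{2i(\zeta-d)x}U_{12}$ and $e^{-2i(\zeta-d)x}U_{21}$.
Divide $[0,L]$ into intervals $I$ of length $\pi/|\zeta-d|$ and one shorter interval.
On each of them $\int_I\|A\|\le C\|(u,v)\|_{L^2(I)}$. So the shorter interval contributes a bounded factor, and
the transfer matrix over any other $I$ has norm at most
\[
1+\Big\|\int_IA\Big\|+C\|(u,v)\|^2_{L^2(I)} .
\]
The exponentials have mean zero on $I$. With $u_I,v_I$ the means of $u,v$, we get
$\sum_I\|\int_IA\|\le C|\la|\sum_I\int_I(|u-u_I|+|v-v_I|)=o(|\la|)$.
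\finishproof

\begin{Lemma}\label{Lem:unique}
The function $M(\cdot)$ determines $q\in L^2$.
\end{Lemma}
{\em Proof.} Suppose that $q$ and $\tilde q$ have the same monodromy, and put $B=\tilde X(x,\la)X(x,\la)^{-1}$.
For large $\la\in S$ the two potentials have the same values $m^\pm(0)$. Hence $B$ maps $\psi^\pm(x)$ to $\tilde\psi^\pm(x)$ if these
solutions are normalized to agree at $x=0$.
By Lemma \ref{Lem:riccati}, $B$ is bounded there, and its off-diagonal part tends to zero.
By the symmetries $B$ is bounded on $\RR$.

Lemma \ref{Lem:liouville} now shows that $B=e^{i\beta(x)\si}$, with $\beta$ real and independent of $\la$.
The off-diagonal part of $\tilde U=i\beta_x\si+BUB^{-1}$ gives $|\tilde u|=|u|$ and $|\tilde v|=|v|$. The diagonal part then gives $\beta_x=0$.
So $B=I$ and $\tilde q=q$.
\finishproof

\section{Compactness of orbits}\label{sec:compact}
For smooth solutions $\Delta$ is conserved because of the Lax pair. By continuity it is conserved for all solutions.

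\vspace{0.2cm}

\noindent{\em Proof of Theorem \ref{Th:main} $(i)$.}
Let $a(t)$ be the reduced potential of $q(t)$, and take any sequence $t_k$. After passing to a subsequence, $a(t_k)=(u_k,v_k,d_k)$
converges weakly to some $a_*=(u_*,v_*,d_*)$. For fixed $\la$ the fundamental solutions are equicontinuous in $x$, so they
converge uniformly to that of $a_*$. Hence $a_*$ also has discriminant $\Delta$.

Let $W=\{\pi/8\le\arg\la<\pi/2,\ |\la|\ge r\}$, with $r$ so large that Lemma \ref{Lem:sign} applies to both $a(0)$ and $a_*$.
On $W$ there is a multiplier $\mu(\la)$ with $|\mu|>1$. For $a\in\{a(0),a_*\}$ its Floquet solution satisfies $|\psi_1|>|\psi_2|$.
Therefore
\[
\kappa_a(\la)=\int_0^L\frac{\partial_x\psi_1}{\psi_1}\,dx=-iL\zeta+O(|\la|)
\]
is a continuous logarithm of $\mu$. So $\kappa_{a(0)}-\kappa_{a_*}$ is a constant in $2\pi i\Z$. We claim that it is zero.

There is $\la_0\in i(r,\infty)$ with $|\Delta(\la_0)|<2$. Otherwise $\mu$ would extend continuously to this half-line with real values.
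Then $\im\kappa_a$ would be constant on it, contrary to the last display.

For any reduced potential with discriminant $\Delta$, the matrix $M(\la_0)$ is an elliptic element of $SU(1,1)$.
So, up to a factor, exactly one Floquet solution at $\la_0$ satisfies $|\psi_1|\ge|\psi_2|$.
Let $\rho(a)$ be the increment of $\arg\psi_1$ over a period. It is continuous with respect to uniform convergence of
fundamental solutions. Since $2\cos\rho=\Delta(\la_0)$, it takes values in a discrete set.
Hence $\rho(a(t))$ is constant, and $\rho(a_*)=\rho(a(0))$.
As $\la\to\la_0$ in $W$, the normalized solutions defining $\kappa_a$ can accumulate only at this Floquet solution. So $\kappa_a(\la)\to i\rho(a)$,
and the claim follows.

By \eqref{e:limits} and the conservation of charge,
\[
Ld_*-\tfrac12\|v_*\|_2^2=-\tfrac14Q=Ld_k-\tfrac12\|v_k\|_2^2 .
\]
Thus $\|v_k\|_2\to\|v_*\|_2$, and $v_k\to v_*$ strongly. By parity, $u_k\to u_*$ strongly.
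The gauge function $\theta$ depends only on $|u|$ and $|v|$, so $q(t_k)$ converges as well.
\finishproof

\section{Normalized differential}\label{sec:diff}
From now on a solution $q(t)$ is fixed, and $M_t$ is its monodromy at time $t$.
We apply Lemmas \ref{Lem:riccati} and \ref{Lem:axis} to the closure of the orbit.
Constants do not depend on $t$ unless this is indicated.

\begin{Lemma}\label{Lem:T}
For each $t$ there is a holomorphic matrix function $T(t,\cdot)$ on $\C^*$ which satisfies \eqref{e:sym} and
\[
T(0)=I,\qquad M_tT(t)=T(t)M_0,\qquad\log\|T(t,\la)\|\le C(1+|t|)\jl^2 .
\]
For $\la\in S$, $|\la|\ge r$, it maps $(1,m^+_0(0))^T$ to $e^{\ell(t,\la)}(1,m^+_t(0))^T$, where
\begin{multline}\label{e:ell}
\ell(t,\la)=\frac1L\int_0^t\!\!\int_0^L(V_{11}+V_{12}m_s^+)\,dx\,ds\\
-\frac1L\Big[\int_0^L(L-x)(U_{11}+U_{12}m_s^+)\,dx\Big]_{s=0}^{s=t}=-it\eta+O(1+|t|).
\end{multline}
\end{Lemma}
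{\em Proof.} For a smooth solution let $T_t=V|_{x=0}T$, $T(0)=I$. By \eqref{e:MTM},
\[
|u(s,0)|\le|u(s_0,s_0-s)|+\int_{s_0}^s|v(\tau,\tau-s)|\,d\tau,
\]
where time is the first argument, and similarly for $v$.
So $\int_{s_0}^{s_0+1}(|u|+|v|)(s,0)\,ds\le C(Q,L)$. The terms of $V$ containing $|u|^2$ and $|v|^2$ are skew-Hermitian, so
the bound on $T$ follows.

At each time, the joint solution $\psi$ starting from $\psi^+$ is a Floquet solution with the expanding multiplier.
Hence $\partial_t\log\psi_1=V_{11}+V_{12}m^+$ and $\partial_x\log\psi_1=U_{11}+U_{12}m^+$. Averaging $\log\psi_1$ over $[0,L]$
gives the formula for $\ell$. The estimate in \eqref{e:ell} follows from $\|m^+\|_2\le C/|\la|$.

In general, approximate $q$ on $[-|t|,|t|]$ by smooth solutions. These eventually stay in the neighborhood ${\mathcal U}$ of Lemma \ref{Lem:riccati}.
Take a limit of their matrices $T(t,\cdot)$ by Montel's theorem.
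\finishproof

Let $\Sigma$ be the normalization of the curve $y^2=R(\la)$, $\la\in\C^*$. It may be disconnected.
We write $p=(\la,y)$ and $\imath p=(\la,-y)$, and $Z=\{\la_j\}$ is the zero set of $R$. Put
\[
N_t=M_t-\tfrac12\Delta I,\qquad\Pi_t(p)=N_t+yI,\qquad g_t(p)=\log\|T(t,\la)\Pi_0(p)\| .
\]
The function $g_t$ is subharmonic on $\Sigma$. We have $N_t^2=RI$. For $\la\notin Z$, $\Pi_t/2y$ is the projection onto one eigenline
of $M_t$ along the other. Its norm is the reciprocal of the sine of the angle between these lines.
As $\det T=1$, it follows that
\begin{equation}\label{e:even}
g_t(p)+g_t(\imath p)=\log\|\Pi_t(p)\|+\log\|\Pi_0(p)\| .
\end{equation}
By \eqref{e:sym}, $g_t(-\la,y)=g_t(\bar\la,\bar y)=g_t(\la,y)$. Over $\B$ we have $\bar y=-y$ and $\bar\la=\pm\la$. Therefore
\begin{equation}\label{e:bands}
g_t(p)=g_t(\imath p)\le\tfrac12\log\big(4\|M_t\|\,\|M_0\|\big)\quad\mbox{over }\B .
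\end{equation}

\begin{Lemma}\label{Lem:h}
There is a harmonic function $h$ on $\Sigma$ which vanishes over $\B$ and satisfies
\[
h(\imath p)=-h(p),\qquad h(-\la,y)=h(\bar\la,\bar y)=h(\la,y),\qquad|h|\le C\jl^2 .
\]
For each $t$ there is $C_t$ such that $g_t-th\le\Lambda+C_t$ over $\RR$.
\end{Lemma}
{\em Proof.} Choose $t_k\to\infty$ such that $q(t_k)$ converges. Let $p_0$ be a point not over $Z$. Pick a column $e$ with $\Pi_0(p_0)e\ne0$ and a row
$c$ with $c\lim\Pi_{t_k}(p_0)\ne0$. The vector $T(t_k)\Pi_0e$ lies in the range of $\Pi_{t_k}$. So, near $p_0$ and for large $k$, $g_{t_k}$ differs by
$O(1)$ from the harmonic function $\log|cT(t_k)\Pi_0e|$.

Moreover $|g_t-g_0|\le\log\|T(t)\|$. Hence a subsequence of $g_{t_k}/t_k$ converges, away from $Z$, to a harmonic function $h$
with $|h|\le C\jl^2$. Its isolated singularities are removable. The symmetries of $h$ and its vanishing over $\B$ follow from \eqref{e:even} and
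the symmetries of $g_t$.

Let $\la\in S$, $|\la|\ge r$, with $r$ increased if necessary, and let $p$ correspond to $\psi^+$. Lemma \ref{Lem:riccati} gives
$\log\|\Pi_t\|=\Lambda+O(1)$. By \eqref{e:ell} and \eqref{e:even},
\[
g_t(p)=\Lambda+t\im\eta+O(1+|t|),\qquad g_t(\imath p)=\Lambda-t\im\eta+O(1+|t|).
\]
So $h(p)=\im\eta+O(1)$, and the last claim holds at such $\la$. It holds on the rest of $\RR$ by the symmetries and by continuity.
\finishproof

\noindent\textit{Periods:} The differential $d\Omega=2\partial h$ is holomorphic on $\Sigma$ and odd under $\imath$. All its periods are purely imaginary.
We always choose primitives with $\re\Omega=h$.

Fix $\la_*\in S$ with $|\la_*|>r$, and a germ of $\Omega$ at the point over $\la_*$ corresponding to $\psi^+$. Put
\[
P=N_0/y,\qquad\Theta=\Omega P .
\]
Then $\Theta$ is holomorphic on the universal cover of $\C^*\setminus Z$. Since $h$ is odd, continuation along a loop replaces
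$\Theta$ by $\Theta+i\omega P$ with $\omega\in\R$.

For each $\la_j\in Z$ fix a small disk $D_j$ around it and a path from $\la_*$ into $D_j\setminus\{\la_j\}$. The preimage of $D_j$ in $\Sigma$ consists of one or two disks.
It therefore carries an odd holomorphic function $\Omega_j$ with real part $h$. The matrix $\Theta_j=\Omega_jP$ is single valued and meromorphic on $D_j$.
At the end of the path it equals $\Theta+i\omega_jP$ with $\omega_j\in\R$.
We denote by $\F$ the countable set of all the numbers $\omega$ and $\omega_j$.

\begin{Lemma}\label{Lem:regular}
If $\la_j$ is simple, or real, or a double zero in $\B$, then $\Theta_j$ can be chosen holomorphic.
\end{Lemma}
{\em Proof.} In the first case $\Omega_j/y$ is holomorphic. In the second case $\la_j$ has even order because $R\le0$ on $\R$. Then $P$ is
meromorphic near $\la_j$ and unitary on $\R$, hence holomorphic. In the third case $h$ vanishes at both points over $\la_j$. We can choose
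$\Omega_j$ to vanish there, and again $\Omega_j/y$ is holomorphic.
\finishproof

We make this choice whenever it is available.

\section{Uniformity}\label{sec:uniformity}
Let $F_t(\la)$ be the maximum of $g_t-th$ over the points of $\Sigma$ above $\la$. This function is subharmonic on $\C^*$.

\begin{Prop}\label{Prop:uniform}
For each $\ep>0$ there is $C_\ep$ such that
\[
F_t(\la)\le\max(\gamma,\Lambda)+\ep\jl+C_\ep\qquad\mbox{for all }t\in\R,\ \la\in\C^* .
\]
\end{Prop}
{\em Proof.} By symmetry it suffices to work in the upper half plane. Let $S'=\{\pi/8\le\arg\la\le7\pi/8\}$.
By Lemma \ref{Lem:sign} and the symmetries, the part of $\{\gamma=0\}\cap S'$ outside some compact subset of $S'$ lies on $i\R$. As $\{\gamma=0\}$ has no isolated
points, that part lies in $\B$.

Restrict the Riesz measure of $\gamma$ to this compact subset, and add its Green potential in the upper half plane to $\gamma$.
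The potential is bounded and continuous, because $\gamma$ is continuous. We obtain a function $\tilde\gamma$ which is harmonic in the interior of $S'\setminus\B$ and satisfies
$\gamma\le\tilde\gamma\le\gamma+C$.

The function $Y=\im(\la-\la^{-1})=\jl\sin\arg\la$ is harmonic. Put $f=F_t-\ep Y$. By \eqref{e:bands}, Lemma \ref{Lem:axis} and unitarity on $\R$,
there is $K$, depending on $\ep$ but not on $t$, such that
\[
f\le K\quad\mbox{on }\B .
\]
Let $b$ be the supremum of $(f-\Lambda)^+$ on the ray $\arg\la=\pi/8$. It is finite by Lemma \ref{Lem:h}, and by symmetry it is also the supremum on
$\arg\la=7\pi/8$.

The function $\max(f-\tilde\gamma,K+1)$ is constant near $\B$, hence subharmonic in the interior of $S'$. It is at most $C_t\jl^2$, and it is bounded on
$\RR\cap S'$ by Lemma \ref{Lem:h} and \eqref{e:gamma}. By Lemma \ref{Lem:PL} $(b)$ it is bounded in $S'$. By Lemma \ref{Lem:PL} $(a)$ it is then bounded
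by its supremum on the two sides of $S'$. Thus
\begin{equation}\label{e:left}
f\le\gamma+b+C_\ep\quad\mbox{in }S' .
\end{equation}
In the sector $0<\arg\la<\pi/4$ the function $f-\Lambda$ is subharmonic. It is at most $K$ on the lower side. By \eqref{e:left} and \eqref{e:gamma} it is at most $b+C_\ep$
on the upper side. Lemma \ref{Lem:PL} $(b)$ gives
\begin{equation}\label{e:right}
f\le\Lambda+\frac{4\arg\la}{\pi}\,b+C_\ep\quad\mbox{for }0\le\arg\la\le\pi/4 .
\end{equation}
Taking $\arg\la=\pi/8$ we find $b\le b/2+C_\ep$. So $b$ is bounded independently of $t$. The claim follows from \eqref{e:left}, \eqref{e:right} and symmetry.
\finishproof

Define
\[
H(t,\la)=T(t,\la)e^{-t\Theta(\la)},\qquad H_j(t,\la)=T(t,\la)e^{-t\Theta_j(\la)} .
\]
These matrices have determinant one, and $M_tH=HM_0$. On the real axis $\Omega$ is imaginary and $P$ is Hermitian, so every branch of $H$ is unitary there.
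From $2y\,e^{-t\Theta}=e^{-t\Omega}\Pi_0(p)-e^{t\Omega}\Pi_0(\imath p)$ we get
\begin{equation}\label{e:Hbound}
\|H^{\pm1}\|,\ \|H_j^{\pm1}\|\le e^{F_t}|R|^{-1/2}
\end{equation}
for all branches. Let $k_j$ be the integer part of half the order of the zero $\la_j$. By \eqref{e:Hbound} and the maximum principle,
$(\la-\la_j)^{k_j}H_j^{\pm1}$ is holomorphic on $D_j$ and bounded uniformly in $t$.

\section{Linearization}\label{sec:linear}
Fix $j$ and write $s=\la-\la_j$, $k=k_j$. Let $\OO$ be the ring of holomorphic germs at $\la_j$, and $\OO^2$ the module of rows over it. Consider
\[
\LL_j(t)=\OO^2e^{-t\Theta_j}=\OO^2H_j(t).
\]
Put $B=s^{-k}N_0$. Then $B^2\in\OO I$. Also $\Theta_j\in\OO B$, because $y/s^k$ is an odd function which is either a unit or a local parameter on $\Sigma$.
So $\MM=\OO^2+\OO^2B$ and $s^k\MM$ are invariant under right multiplication by $\Theta_j$ and by $e^{t\Theta_j}$. It follows that
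\[
s^k\OO^2\subset s^k\MM\subset\LL_j(t)\subset\MM\subset s^{-k}\OO^2 .
\]
We regard $\LL_j(t)$ as a point of a Grassmannian ${\rm Gr}_j$ of subspaces of the finite dimensional space $\MM/s^k\MM$.
It moves under the linear flow induced by $-\Theta_j$. Define
\[
\xi(t)=\Big((e^{it\omega})_{\omega\in\F},\,(\LL_j(t))_j\Big)\in(S^1)^\F\times\prod_j{\rm Gr}_j .
\]
This product is compact and metrizable. Finally put
\[
\alpha(t)=2\im\big(\ell(t,\la_*)-t\Omega(\la_*)\big),\qquad w(t)=e^{-i\alpha(t)}q(t).
\]
The function $\alpha$ is continuous by \eqref{e:ell}.

\begin{Prop}\label{Prop:injective}
Assume that $\xi(t_n)$ and $\xi(t_n')$ have the same limit, and that $q(t_n)\to q_\infty$, $q(t_n')\to q_\infty'$.
Then, along a subsequence, $H(t_n)\to H_\infty$ and $H(t_n')\to H_\infty'$ locally uniformly on the universal cover, and for some $\beta\in\R$
\[
H_\infty'=e^{i\beta\si}H_\infty,\qquad q_\infty'=e^{2i\beta}q_\infty .
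\]
Along this subsequence $w(t_n)$ and $w(t_n')$ have the same limit.
\end{Prop}
{\em Proof.} By \eqref{e:Hbound} and Montel's theorem we may assume that $H$ and all $H_j$ converge along both sequences.
Denote the limits of $H_j$ by $H_{j,\infty}$ and $H'_{j,\infty}$, and put $E=H_\infty'H_\infty^{-1}$.
Continuation along a loop multiplies $H(t)$ on the right by $\cos(t\omega)-i\sin(t\omega)P$ with $\omega\in\F$. This factor has the same limit along both sequences.
So $E$ is single valued on $\C^*\setminus Z$. For the same reason $E=H_{j,\infty}'H_{j,\infty}^{-1}$ near $\la_j$.

{\em $E$ is holomorphic at $\la_j$.} Modulo $s^k\OO^2$, a row $c$ of $H'_{j,\infty}$ lies in $\lim\LL_j(t_n')=\lim\LL_j(t_n)$. Hence there are Laurent
polynomials $c_n\in\LL_j(t_n)$ which converge to the truncation of $c$ modulo $s^k\OO^2$. The rows $c_nH_j(t_n)^{-1}$ are holomorphic, and
$H_{j,\infty}^{-1}$ has a pole of order at most $k$. So $cH_{j,\infty}^{-1}$ is holomorphic.

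{\em $E$ is constant.} It is unitary on the real axis. By \eqref{e:Hbound} and Proposition \ref{Prop:uniform},
\[
\log\|E\|\le2\max(\gamma,\Lambda)-\log|R|+2\ep\jl+2C_\ep .
\]
On $\RR$ we have $\log|R|=2\Lambda+O(1)$ for large $\jl$. So $\log\|E\|\le2\ep\jl+C_\ep'$ on $\RR$.

Given any $\la$ with $\jl$ large, choose $\la'\in\RR$ with $|\la'|=|\la|$ and $|\la-\la'|<\frac25|\la|$.
For a suitable $C$, the function $C\jl^2-\log|R(\cdot)|$ is a nonnegative superharmonic majorant of $\log\|E\|$ on the disk of radius $|\la|/2$
about $\la'$. Its value at $\la'$ is at most $C\jl^2$. Its mean over the disk of radius $|\la|/10$ about $\la$ is therefore at most $25C\jl^2$.
Hence $\log\|E(\la)\|\le25C\jl^2$, and Lemma \ref{Lem:liouville} shows that $E$ is a constant matrix in $SU(2)$.

Now $E$ conjugates the monodromy of $q_\infty$ to that of $q_\infty'$, so it maps expanding eigenlines to expanding eigenlines. By \eqref{e:limits} it preserves
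the line through $(1,0)^T$. Thus $E=e^{i\beta\si}$. Since $EJ_uE^{-1}=J_{e^{2i\beta}u}$, Lemma \ref{Lem:unique} gives $q_\infty'=e^{2i\beta}q_\infty$.

Finally, $H(t,\la_*)$ maps $(1,m_0^+(0))^T$ to $e^{\ell-t\Omega}(1,m_t^+(0))^T$. So $e^{\ell-t\Omega}$ has nonzero limits along both sequences, and their ratio is
$e^{i\beta}$. The limits of $e^{i\alpha}$ thus have ratio $e^{2i\beta}$.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:main} $(ii)$, $(iii)$.}
By $(i)$ and Proposition \ref{Prop:injective}, convergence of $\xi(t_n)$ implies convergence of $w(t_n)$, and the second limit depends only on the first.
Hence $w=\Phi\circ\xi$ for a continuous map $\Phi$ from the compact set $\overline{\xi(\R)}$ to $L^2$.

Apply Lemma \ref{Lem:grass} to each factor ${\rm Gr}_j$. We obtain a compact abelian group acting continuously on the product, a one-parameter subgroup $G(t)$ of it, and
points $\xi^\pm$, such that
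\[
\mathop{\rm dist}\big(\xi(t),G(t)\xi^\pm\big)\to0\quad\mbox{as }t\to\pm\infty .
\]
There are $\tau_n\to+\infty$ with $G(\tau_n)\to1$. Then $\xi(t\pm\tau_n)\to G(t)\xi^\pm$, so these points lie in $\overline{\xi(\R)}$.
The functions $w^\pm(t)=\Phi(G(t)\xi^\pm)$ are almost periodic, and $(ii)$ follows from the uniform continuity of $\Phi$. We also record that
\begin{equation}\label{e:translates}
w^\pm(t)=\lim_{n\to\infty}w(t\pm\tau_n).
\end{equation}
Under the assumption of $(iii)$, all $\LL_j(t)$ are constant by Lemma \ref{Lem:regular}. Then $\xi$ and $w$ are almost periodic.
\finishproof

\section{Potentials in $H^1$}\label{sec:H1}
To remove the phase we control $H$ at the two ends of $\C^*$. Put $\chi=(L\la^2+Q)/4$.

\begin{Lemma}\label{Lem:H1}
As $\la\to\infty$, uniformly on bounded subsets of $H^1$,
\[
M(\la)=e^{-i\chi\si}+O\big(|\la|^{-1}e^{|\im\chi|}\big).
\]
\end{Lemma}
{\em Proof.} The substitution $\psi=(I-i\la^{-1}\si J_v)\phi$ replaces $U$ by $-\frac i4(\la^2+|u|^2+|v|^2)\si$ plus a term of size $O(1/|\la|)$ in $L^1$.
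Now apply Gronwall's inequality.
\finishproof

Let $q_0\in H^1$. For a large integer $n_0$ put
\begin{align*}
\D'&=\{\la\,|\,|\chi|>(n_0+\tfrac14)\pi,\ \mathop{\rm dist}(\chi,\pi\Z)>\pi/16\},\\
\D&=\{\la\,|\,|\chi|\ge(n_0+\tfrac12)\pi,\ \mathop{\rm dist}(\chi,\pi\Z)\ge\pi/4\}.
\end{align*}
By Lemma \ref{Lem:H1}, over $\D'$ there is a sheet on which
\begin{equation}\label{e:sheet}
y=-i\sin\chi\,\big(1+O(1/|\la|)\big),\qquad P=\si+O(1/|\la|).
\end{equation}
For $|n|>n_0$ the set $|\chi-n\pi|<\pi/4$ consists of two topological disks, each symmetric about one of the axes. By Rouch\'e's theorem each contains two zeros of $R$.
If these coincide, the double zero lies on that axis. It belongs to $\B$, since $R<0$ where the axis meets the boundary of the disk.

On the sheet \eqref{e:sheet} we have $y(\bar\la)=-\overline{y(\la)}$ and $y(-\la)=y(\la)$. So $h$ changes sign under reflection in either axis.
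Its flux through any loop symmetric about an axis therefore vanishes. Such loops generate the homology of $\D'$, so $\Omega$ and $H$ have single valued
branches on $\D'$. We fix one of them.

\begin{Prop}\label{Prop:ends}
As $\la\to\infty$ in $\D$, $H(t,\la)$ converges to a unitary matrix $H(t,\infty)$, uniformly in $t\in\R$.
\end{Prop}
{\em Proof.} For fixed $t$, Lemma \ref{Lem:H1} shows that $M_0$ and $M_t$ are bounded on $i\R$. So the proof of Proposition \ref{Prop:uniform} works with $\ep=0$
and constants depending on $t$. By \eqref{e:Hbound} and \eqref{e:sheet}, $b(t)=\sup_\D\|H(t,\cdot)\|$ is finite.

Consider one of the disks $|\chi-n\pi|<\pi/4$. There is $\omega\in\R$ such that $\Theta-i\omega P$ extends holomorphically to it.
For a double zero this is Lemma \ref{Lem:regular}. For two simple zeros, the preimage of the disk is an annulus on which $\Omega$ is single valued.
Then $\Omega+\Omega\circ\imath$ is a constant $2i\omega$, and $(\Omega-i\omega)/y$ is holomorphic.

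Thus $\tilde H=He^{it\omega P}$ is holomorphic in the disk, and $\|\tilde H\|\le Cb(t)$ by the maximum principle.
The curve $\Gamma_n=\{|\chi-n\pi|=\pi/8\}$ has length $O(|n|^{-1/2})$. On it, by \eqref{e:sheet},
\[
H=\tilde He^{-it\omega\si}+O\big(b(t)|n|^{-1/2}\big).
\]
The first term does not contribute to the Cauchy integral over $\Gamma_n$ at a point $\la\in\D$. Using $|\la-\la'|^{-1}=|\la+\la'|/|\la^2-\la'^2|$, the sum of these Cauchy
integrals is bounded by
\[
Cb(t)\sum_{|n|>n_0}\frac{|\la|+|n|^{1/2}}{|n|\,|\chi-n\pi|}\le Cb(t)\frac{\log|\la|}{|\la|},
\]
with $C$ independent of $n_0$. To see the last inequality, split the sum at $|n|\pi=|\chi|/2$ and $|n|\pi=2|\chi|$.

The Cauchy integral over $|\chi|=(n_0+\frac38)\pi$ is at most $C_{n_0}/|\la|$, uniformly in $t$, by Proposition \ref{Prop:uniform}.
The Cauchy integrals over $|\chi|=(n+\frac12)\pi$ tend to a constant matrix $H(t,\infty)$ along a sequence $n\to\infty$. Cauchy's formula gives
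\[
\|H(t,\la)-H(t,\infty)\|\le\frac{C_{n_0}+Cb(t)\log|\la|}{|\la|},\qquad\la\in\D .
\]
Letting $\la\to\infty$ along the real axis shows that $H(t,\infty)$ is unitary. If $n_0$ is large, we get $b(t)\le1+C_{n_0}+b(t)/2$. So $b$ is bounded, and the claim follows.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:H1}.}
By \eqref{e:ell} and \eqref{e:limits}, $\ell(t,\la)+it\eta\to i\varphi(t)$ as $\la\to\infty$ in $S$, where
\[
4L\,\varphi(t)=\int_0^t\big(\|u\|_2^2-\|v\|_2^2\big)\,ds+\Big[\int_0^L(L-x)(|u|^2+|v|^2)\,dx\Big]_{s=0}^{s=t}.
\]
By Proposition \ref{Prop:ends}, $e^{\ell-t\Omega}$ tends to $H_{11}(t,\infty)$, and this limit has modulus one. So $e^{-t(\Omega+i\eta)}$ has a unimodular limit
for every real $t$. This forces $\Omega+i\eta$ to converge to an imaginary number. Hence
\[
H_{11}(t,\infty)=e^{i\varphi(t)+it\omega_\infty},\qquad\omega_\infty\in\R .
\]
Parity changes the sign of $\varphi$, because the charge is conserved. So a fixed branch of $H$ also converges as $\la\to0$ in the corresponding region, uniformly in $t$, and
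$H_{11}(t,0)=e^{-i\varphi(t)+it\omega_0}$ with $\omega_0\in\R$. Therefore
\[
H_{11}(t,0)\,H_{11}(t,\infty)=e^{it(\omega_0+\omega_\infty)} .
\]
Add $\omega_0+\omega_\infty$ to $\F$. In Proposition \ref{Prop:injective} the right hand side then has the same limit along $t_n$ and $t_n'$.
By the uniformity in Proposition \ref{Prop:ends}, the two limits of the left hand side differ by the factor $e^{2i\beta}$. Hence $e^{2i\beta}=1$ and $q_\infty'=q_\infty$.
The proof of $(ii)$ and $(iii)$ now applies with $w=q$. By \eqref{e:translates} and the continuity of the flow, $w^\pm$ are solutions.

It remains to prove the last statement. Fix an open ball about $0$ in $H^1$, and choose $n_0$ uniformly on it. Consider the annulus bounded by the curve $|\chi|=(n_0+\frac12)\pi$ and
its image under $\la\mapsto\la^{-1}$. There are no zeros of $R$ on its boundary, and the zeros outside it satisfy the assumption of $(iii)$.

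For $q_0=0$ we have $R=-\sin^2L\zeta$, whose zeros are double and lie in $\B$. For small $q_0$, a small disk about each of those in the annulus contains two zeros of $R$, and the annulus contains no others.
As before, a double zero lies in $\B$. So $(iii)$ applies to all small $q_0$.

The discriminant of the monic polynomial formed from the zeros of $R$ in the annulus is a real analytic function on the ball. Where it is nonzero, $(iii)$ applies.
It suffices to show that it does not vanish identically. Choose $(u,v)\in H^1$ such that
\[
c(\la_0)=\frac12\int_0^Le^{2i\zeta(\la_0)x}\big(\la_0v-\la_0^{-1}u\big)\,dx\ne0
\]
at each of the finitely many zeros $\la_0$ of $\sin L\zeta$ in the annulus. For $q_0=\ep(u,v)$, first order perturbation theory for $M$ gives
\[
\ep^{-2}R(\la_0+\ep z)\to-\big(L\zeta'(\la_0)z\big)^2\mp|c(\la_0)|^2\quad\mbox{as }\ep\to0,
\]
with the upper sign for real $\la_0$ and the lower sign for imaginary $\la_0$. By Hurwitz's theorem all zeros in the annulus are simple for small $\ep>0$.
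\finishproof

\section{Appendix A: Estimates in sectors}
The first lemma is the classical Phragm\'en--Lindel\"of theorem for a strip, written in the variable $\log\la$.

\begin{Lemma}\label{Lem:PL}
Let $f$ be subharmonic in an open sector with vertex $0$, upper semicontinuous on its closure in $\C^*$, and at most $K$ on its two sides.
Then $f\le K$ in each of the following cases:
\begin{itemize}
\item[$(a)$] $f$ is bounded above;
\item[$(b)$] the opening is less than $\pi/2$ and $f\le C\jl^2$;
\item[$(c)$] the opening is $\pi$ and $f^+=o(\jl)$ as $\jl\to\infty$.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{Lem:liouville}
Let $E$ be a holomorphic matrix function on $\C^*$ which is unitary on the real axis and satisfies $\log\|E\|\le C\jl^2$.
Assume that for each $\ep>0$, $\log\|E\|\le\ep\jl+C_\ep$ on $\RR$. Then $E$ is constant.
\end{Lemma}
{\em Proof.} Two consecutive rays of $\RR$ bound a sector of opening at most $\pi/4$. Let $\theta_0$ be the direction of its bisector.
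Apply Lemma \ref{Lem:PL} $(b)$ to $\log\|E\|-2\ep\jl\cos(\arg\la-\theta_0)$, where the subtracted function is harmonic.
This gives $\log\|E\|\le2\ep\jl+C_\ep$ on $\C^*$. By Lemma \ref{Lem:PL} $(c)$, $\|E\|\le1$ in both half planes. Liouville's theorem completes the proof.
\finishproof

\section{Appendix B: Flows on Grassmannians}
\begin{Lemma}\label{Lem:grass}
Let $A$ be a linear operator on a finite dimensional complex vector space, and let $\LL$ be a subspace.
There are a diagonalizable operator $A_e$ with imaginary eigenvalues and subspaces $\LL^\pm$ such that
the distance between $e^{tA}\LL$ and $e^{tA_e}\LL^\pm$ in the Grassmannian tends to zero as $t\to\pm\infty$.
\end{Lemma}
{\em Proof.} Let $A_e$ act as $i\im\mu$ on the generalized eigenspace of each eigenvalue $\mu$ of $A$. Then $A'=A-A_e$ commutes with $A_e$ and has real eigenvalues.
The Pl\"ucker vector of $e^{tA'}\LL$ is a finite sum of constant vectors multiplied by functions $t^ke^{ct}$ with $c\in\R$. One term dominates as $t\to+\infty$, and one as
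$t\to-\infty$. So $e^{tA'}\LL$ has limits $\LL^\pm$. The operators $e^{tA_e}$ lie in a compact torus, so they act equicontinuously on the Grassmannian.
\finishproof

\end{document}
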